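\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\begin{abstract}
We use holomorphic discs determined by a slowly varying K\"ahler potential to prove that every finitely presented group is the fundamental group of a compact quaternionic contact manifold, in each dimension $4n+3\ge7$. More precisely, a regular neighborhood in $\R^{4n+4}$ of any finite complex of dimension at most $n+1$ carries a complete quaternionic K\"ahler metric whose conformal infinity is a real analytic quaternionic contact structure on the whole boundary. We also show that every compact, real analytic, strictly pseudoconvex CR manifold of dimension $2n+1\ge5$ is the fixed point set of a circle action on a compact quaternionic contact manifold of dimension $4n+3$. None of these structures is conformal to a qc-Einstein one, even locally.
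\end{abstract}

\title{On the existence of compact quaternionic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2} \tableofcontents

\section{Introduction}

Quaternionic contact (qc) structures were introduced by O.~Biquard \cite{Biq1} as the geometry at infinity of quaternionic K\"ahler metrics, following C.~LeBrun's deformations of the quaternionic hyperbolic ball \cite{LeB2}. Their local theory is well understood. Every real analytic qc structure is the conformal infinity of a unique germ of a quaternionic K\"ahler metric \cite{Biq1}, \cite{D}. I.~Minchev and J.~Slov\'ak \cite{MS2} showed that in dimension $4n+3$ these structures depend on $2n+2$ functions of $2n+3$ variables.

Much less is known about which compact manifolds admit them. The defining equations are overdetermined, so local solutions cannot be patched by a partition of unity. As far as we know, the compact examples in the literature come from four sources: qc-Einstein manifolds, such as the 3-Sasakian ones \cite{IMV1}, \cite{IMV2}; discrete subgroups of $Sp(n+1,1)$ \cite{SW}; small deformations of the sphere \cite{LeB2}, \cite{Biq2}, \cite{D}; and quaternionic quotients \cite{Gal}. Their topology is correspondingly special. The complete quaternionic K\"ahler metrics produced by the c-map \cite{CDS} are not of the asymptotic type that yields a compact qc boundary.

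The situation in CR geometry is very different. By Y.~Eliashberg's theorem \cite{El}, a strictly pseudoconvex domain of complex dimension $n+1$ can have the homotopy type of any finite connected complex of dimension at most $n+1$. There is also a way of passing from complex to quaternionic geometry. The construction of B.~Feix \cite{F} and D.~Kaledin \cite{K}, in the form given by Kuzenko, Lindstr\"om and von Unge \cite{KLU} and by Bor\'owka and Calderbank \cite{BC}, \cite{Bor}, associates a quaternionic K\"ahler metric to a real analytic K\"ahler metric. However, it produces this metric only near the zero section of a twisted cotangent bundle, and gives no information about a boundary at infinity.

In the present paper we show that, for a suitable K\"ahler potential on a strictly pseudoconvex domain, the resulting metric is complete and has a \emph{compact} qc manifold as its conformal infinity. This is our main result, Theorem~\ref{main}. It follows that every compact, real analytic, strictly pseudoconvex CR manifold of dimension at least five sits in a compact qc manifold (Corollary~\ref{corCR}). It also follows that qc manifolds are topologically flexible (Corollaries~\ref{corW} and~\ref{corG}). In every dimension they have arbitrary finitely presented fundamental groups, and the boundary of every compact spin $8$-manifold with handles of index at most two is a qc manifold. All these structures lie, near each of their points, outside the 3-Sasaki like class discussed in \cite{MS2}.

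The choice of potential has to meet two conflicting requirements. To control the whole fibers of the cotangent bundle, we need the K\"ahler metric to be almost homogeneous. This can be achieved by multiplying it by a large constant. But for the fibers to close up smoothly over the boundary of the domain, we need its curvature at infinity to be exactly that of complex hyperbolic space inside quaternionic hyperbolic space, which fixes the constant. We therefore let the factor vary very slowly, from a large value in the interior to the prescribed value at the boundary. At the prescribed value, the usual hemispheres of the twistor lines reach the singularities of the limiting potential, and we avoid them by tilting the hemispheres.

The twistor gluing we use is that of \cite{F}, \cite{BC}, written in terms of discs as in \cite{KLU}. The linear discs of the homogeneous models are familiar from \cite{AKL}. The description of infinity by twistor lines tangent to the contact distribution is due to LeBrun \cite{LeB2} and Biquard \cite{Biq1}. The rescaling at the boundary is Pinchuk's method \cite{Pin}. The corresponding compactification of the K\"ahler metric alone is studied by \v Cap and Gover \cite{CG}.

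\section{Quaternionic contact structures as boundaries of spaces of holomorphic discs}

Throughout the paper $n\ge1$ and $m=n+1$. The indices $s,t$ on $\eta$, $\xi$ and $I$ run from $1$ to $3$.

\subsection{Quaternionic contact manifolds}
A qc structure on a manifold $M^{4n+3}$ is a distribution $H$ of codimension three with the following property. Locally, $H$ is the common kernel of one-forms $\eta_s$ such that
\[
d\eta_s(X,X')=2g_H(I_sX,X'),\qquad X,X'\in H,
\]
where $g_H$ is a positive definite metric on $H$ and $I_1,I_2,I_3$ satisfy the quaternion relations. We also require Reeb vector fields $\xi_s$, i.e.,
\begin{equation}\label{reeb}
\eta_s(\xi_t)=\delta_{st},\qquad d\eta_s(\xi_t,X)=-d\eta_t(\xi_s,X),\quad X\in H.
\end{equation}
They exist automatically if $n>1$ (cf. \cite{Biq1}, \cite{D}).

A quaternionic K\"ahler metric $g$ on the interior of a manifold $\overline X$ with boundary $M$ is \emph{asymptotically hyperbolic}, with conformal infinity $H$, if near each point of $M$
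\begin{equation}\label{AH}
g=\frac{\tfrac14dr^2+\eta_1^2+\eta_2^2+\eta_3^2}{r^2}+\frac{\gamma}{r}.
\end{equation}
Here $r$ is a defining function of $M$, and $r$, $\eta_s$, $\gamma$ are real analytic up to $M$. Along $M$, the forms $\eta_s$ define $H$ and $\gamma|_H=g_H$. If $\overline X$ is compact, such a metric is complete, since $d\log r$ has bounded length.

\subsection{Twistor lines}\label{lines}
Let $Z$ be a complex manifold of dimension $2m+1$ with a holomorphic contact form $\theta$, taking values in a line bundle $\mathcal L$. Let $\tau$ be an antiholomorphic involution of $Z$, without fixed points, that preserves $\ker\theta$. A \emph{twistor line} is a $\tau$-invariant smooth rational curve $\ell$ with normal bundle $\OO(1)^{2m}$. The twistor lines near $\ell$ form a real analytic manifold $Y$ of dimension $4m$. Since $\mathcal L^{m+1}\cong K_Z^{-1}$, the degree of $\mathcal L$ on $\ell$ is two. Hence the restriction of $\theta$ to $T\ell$ vanishes either nowhere or identically. In the second case we call $\ell$ \emph{null}.

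We recall the inverse twistor construction \cite{HKLR}, \cite{LeB1}, \cite{Sw}. Near $\ell$, let $\widehat Z$ be the complement of the zero section in $\mathcal L^{-1/2}$. The form $\theta$ defines a one-form $\Theta$ of weight two on $\widehat Z$, and $d\Theta$ is symplectic. The involution lifts, uniquely up to sign, to a quaternionic structure taking $\Theta$ to $\overline\Theta$. Let $U$ be the set of holomorphic maps $\C^2\setminus0\to\widehat Z$ that are homogeneous of degree one, commute with the quaternionic structures, and parametrize a line of $Y$.

These maps are real sections of $(\widehat Z\times(\C^2\setminus0))/\C^*\to\C P^1$. Their normal bundle is an extension of $\OO(1)^{2m}$ by $\OO(1)^2$, so it equals $\OO(1)^{2m+2}$, whether or not the line is null. By \cite{HKLR}, $U$ has a pseudo-hyperk\"ahler structure $(G,I_s)$ whose complex symplectic forms are the pullbacks of $d\Theta$ by the evaluation maps. Changing the lift of $\tau$ changes the sign of $G$.

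The group $\HH^*$ acts on $U$ by precomposition, with quotient $Y$, and makes $U$ a hyperk\"ahler cone \cite{Sw}. This means that the generator $\E$ of $\R^+$ satisfies $\nabla\E=\mathrm{id}$ and that the fields $I_s\E$ generate $Sp(1)$. Thus the tensors $\chi=G(\E,\E)$, $\eta_0=G(\E,\cdot)$ and $\eta_s=G(I_s\E,\cdot)$ satisfy
\begin{equation}\label{cone}
d\chi=2\eta_0,\qquad d\eta_s=2G(I_s\cdot,\cdot).
\end{equation}
The $I_1$-holomorphic evaluation map pulls $\Theta$ back to a constant multiple of $\eta_2+i\eta_3$, and the flow of $I_2\E$ moves the point of evaluation along the line. Therefore, up to a nowhere vanishing factor, $\chi$ is the restriction of $\theta$ to the line.

We call a line \emph{admissible} if one of $\pm G$ has signature $(4m,4)$, and we then take $G$ with that signature. An admissible line is \emph{timelike} if $\chi<0$. Admissibility is constant in connected families of lines. Being timelike is constant in connected families of non-null lines.

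\begin{lemma}\label{infinity}
In a manifold $Y$ of admissible lines, the null lines form a real analytic hypersurface with a canonical qc structure. The timelike lines carry a canonical quaternionic K\"ahler metric of negative scalar curvature, which has this qc structure as its conformal infinity.
\end{lemma}

\begin{proof}
On $\{\chi<0\}/\HH^*$, the restriction of $-G/\chi$ to $(\HH\E)^\perp$ induces a positive definite quaternionic K\"ahler metric with the scalar curvature of quaternionic hyperbolic space \cite{Sw}. Identify $Y$ locally with a real analytic section of $U\to Y$ and put $r=-\chi$. The metric is then $G/r+(\eta_0^2+\dots+\eta_3^2)/r^2$. By \eqref{cone}, this has the form \eqref{AH}.

Where $\chi=0$, the four independent forms $\eta_0,\dots,\eta_3$ vanish on $\HH\E$, so they remain independent on $Y$. In particular $dr\ne0$. Their common kernel $H$ is isomorphic to $(\HH\E)^\perp/\HH\E$. This is the maximal quaternionic subspace of $\ker dr$, and $G$ is positive definite on it. By \eqref{cone}, it remains only to find the Reeb fields.

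Choose $F\in TU$ orthogonal to $H$ with $\eta_0(F)=1$ and $\eta_s(F)=0$. Let $\xi_t\in TY$ be congruent to $I_tF$ modulo $\HH\E$. Then $dr(\xi_t)=0$ and $\eta_s(\xi_t)=\delta_{st}$. For $X\in H$ we have $d\eta_s(\xi_t,X)=2G(I_sI_tF,X)$, which is skew-symmetric in $s,t$ because $G(F,X)=0$. This proves \eqref{reeb}.
\end{proof}

\subsection{Conventions for potentials and discs}\label{discs}
A \emph{potential} is a holomorphic function $k(z,\tilde z)$, on an open subset of $\C^m\times\C^m$, such that $\overline{k(z,\tilde z)}=k(\overline{\tilde z},\bar z)$. It is \emph{nondegenerate} where
\[
\det\begin{pmatrix}k&k_{\tilde z}\\ k_z&k_{z\tilde z}\end{pmatrix}\ne0.
\]
Consider two copies of $\C^{2m+1}$, with contact forms $\theta_+=dq-p\cdot dz$ and $\theta_-=d\tilde q-\tilde p\cdot d\tilde z$. For $\lambda\in\C^*$ we define
\begin{equation}\label{jpm}
\begin{aligned}
j_+(z,\tilde z,\lambda)&=(z,p,q)=(z,\ 2\lambda k_z,\ \lambda k),\\
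j_-(z,\tilde z,\lambda)&=(\tilde z,\tilde p,\tilde q)=(\tilde z,\ -2\lambda^{-1}k_{\tilde z},\ -\lambda^{-1}k).
\end{aligned}
\end{equation}
These are local biholomorphisms where $k$ is nondegenerate, and
\begin{equation}\label{contact}
j_+^*\theta_+=k\,d\lambda+\lambda(k_{\tilde z}\cdot d\tilde z-k_z\cdot dz)=\lambda^2j_-^*\theta_-.
\end{equation}
The involution $\tau(z,\tilde z,\lambda)=(\overline{\tilde z},\bar z,-1/\bar\lambda)$ satisfies $j_-\circ\tau=\overline{j_+}$.

The construction is invariant under holomorphic changes of the coordinates $z$. It is also invariant under the \emph{gauge transformations}
\begin{equation}\label{gauge}
k\mapsto e^{h(z)+\bar h(\tilde z)}k,\qquad \lambda\mapsto e^{h(z)-\bar h(\tilde z)}\lambda,\qquad (p,q)\mapsto e^{2h}(p+2qh_z,\ q),
\end{equation}
where $h$ is holomorphic and $\bar h(\tilde z)=\overline{h(\overline{\tilde z})}$. Thus $(z,p,q)$ are coordinates on the bundle of $1$-jets of a line bundle $L$, in a frame of length $1/k(z,\bar z)$. The hypersurface $\{q=0\}$ is the cotangent bundle twisted by $L$.

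Write $\zeta^*=-1/\bar\zeta$ for the antipodal map of $\C P^1$. For $|b|<1$, let
\[
\Delta_b=\{\zeta:\ |\zeta-b|\le|1+\bar b\zeta|\}
\]
be the hemisphere with center $b$. It contains $0$ in its interior and does not contain $\infty$.

A \emph{disc for $k$ with center $b$} is a holomorphic embedding $f=(z,p,q)$ of a neighborhood of $\Delta_b$ such that, near $\partial\Delta_b$,
\begin{equation}\label{RH}
f=j_+(z,\tilde z,\lambda),\qquad \tilde z(\zeta)=\overline{z(\zeta^*)},\qquad \lambda(\zeta)\,\overline{\lambda(\zeta^*)}=-1
\end{equation}
for some holomorphic function $\lambda$. We require $k$ to be defined and nondegenerate only along the loop $(z,\tilde z)(\partial\Delta_b)$.

By \eqref{RH}, the map $\overline{f(\zeta^*)}$ equals $j_-(z,\tilde z,\lambda)$ near $\partial\Delta_b$. Take thin neighborhoods of $f(\Delta_b)$ and of its conjugate, and identify them near the boundary curves by $j_-\circ j_+^{-1}$. By \eqref{contact}, we obtain a germ $Z(f)$ of a contact manifold with an involution, along an invariant rational curve $\ell(f)$. The bundle $\mathcal L$ has transition function $\lambda^2$.

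We call $f$ \emph{regular} if $\ell(f)$ is a twistor line, the only zero of $q$ in $\Delta_b$ is $\zeta=0$, and $q'(0)>0$. The functions $q$ and $-\tilde q$ define a section of $\mathcal L$, again denoted by $q$. For a regular disc it has simple zeros at $0$ and $\infty$ only. Hence, on $\ell(f)$,
\begin{equation}\label{sigma}
\frac{\theta}{q}=\sigma\,\frac{d\zeta}{\zeta}
\end{equation}
for a constant $\sigma=\sigma(f)$. This constant is real because $\tau^*(\theta/q)=-\overline{\theta/q}$. The line is null exactly when $\sigma=0$.

\subsection{Deformations of regular discs}

\begin{lemma}\label{stable}
Let $f$ be a regular disc for $k$ with center $b$. Let $k'$ be a potential uniformly close to $k$ on a fixed neighborhood of the loop, and let $y\in\{q=0\}$ be close to $f(0)$. Then there is a unique regular disc $f_y$ for $k'$ which is close to $f$ and satisfies $f_y(0)=y$. It is a disc for every center close to $b$. It depends real analytically on $y$, and it depends continuously on $k'$ together with all its derivatives in $y$. For $k'=k$, the map $y\mapsto\ell(f_y)$ is a chart on the manifold of twistor lines of $Z(f)$.
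\end{lemma}

\begin{proof}
Enlarge $\Delta_b$ and its complement slightly, symmetrically under the antipodal map. We look for bounded holomorphic maps $f_\pm$ on the two enlarged discs satisfying
\[
f_-=j_-\circ j_+^{-1}\circ f_+\quad\text{on the common annulus},\qquad f_+(0)=y,\qquad f_-(\infty)=\bar y.
\]
We also require that $q'(0)$ be the negative of the coefficient of $\zeta^{-1}$ in $\tilde q$.

The linearization of the first equation is the \v Cech differential of $TZ(f)|_{\ell(f)}=\OO(2)\oplus\OO(1)^{2m}$. It is surjective, with a kernel of dimension $4m+3$, and this is the number of remaining conditions. An element of the kernel that vanishes at $0$ and $\infty$ is a multiple of $\zeta\partial_\zeta$. The last condition forces this multiple to be zero, since $q'(0)\ne0$. So the implicit function theorem applies.

The system is invariant under $f_\pm(\zeta)\mapsto\overline{f_\mp(\zeta^*)}$. By uniqueness so is its solution, which gives \eqref{RH} and shows that $q'(0)$ is real. The other conditions of regularity are open. Finally, $\ell(f)$ is transverse to $\{q=0\}$, and the $\tau$-invariant sections of $\OO(1)^{2m}$ are parametrized by their values at $0$. This gives the last assertion.
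\end{proof}

The metrics of Section~\ref{lines} are computed from the derivatives of the family $f_y$. Hence they also depend continuously on $k'$, with all their derivatives.

\subsection{The homogeneous models}\label{models}
Let $1\le\kappa<\infty$ and $\alpha\in\C^m$. For the potentials $(1-w\cdot\tilde w)^\kappa$ and $e^{-w\cdot\tilde w}$, the equations \eqref{RH} are solved by
\begin{equation}\label{linear}
w=\alpha\zeta,\qquad \tilde w=-\bar\alpha/\zeta,\qquad \lambda=\zeta,
\end{equation}
with any center. Indeed, $w\cdot\tilde w=-|\alpha|^2$ is constant, and \eqref{jpm}, \eqref{sigma} give, respectively,
\begin{equation}\label{modelpq}
\begin{aligned}
p&=2\kappa\bar\alpha(1+|\alpha|^2)^{\kappa-1},& q&=\zeta(1+|\alpha|^2)^\kappa,& \sigma&=\frac{1-(2\kappa-1)|\alpha|^2}{1+|\alpha|^2};\\
p&=2\bar\alpha\, e^{|\alpha|^2},& q&=\zeta e^{|\alpha|^2},& \sigma&=1-2|\alpha|^2.
\end{aligned}
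\end{equation}
In both cases $\alpha\mapsto p$ is a diffeomorphism of $\C^m$ taking rays to rays.

All these discs are regular. To see this, note that $\lambda$ has winding number one. So $\mathcal L$ has degree two, and the normal bundle $\nu$ has degree $2m$. The automorphisms of the ball, respectively the translations of $\C^m$, preserve the potential up to gauge. Applying those close to the identity and varying $\alpha$, we obtain a family of invariant curves whose intersection point with $\{q=0\}$ moves in every direction. Thus the invariant sections of $\nu$ evaluate onto $\nu_0$, and their complex span evaluates onto $\nu_0\oplus\nu_\infty$. Every summand of $\nu$ therefore has degree at least one, and $\nu=\OO(1)^{2m}$.

We will need the first model in the gauge of the Siegel domain. The Cayley transform $u_1=(1-w_1)/(1+w_1)$, $u'=w'/(1+w_1)$ gives
\begin{equation}\label{P}
P\overset{def}{=}\frac{u_1+\tilde u_1}{2}-u'\cdot\tilde u'=\frac{1-w\cdot\tilde w}{(1+w_1)(1+\tilde w_1)}.
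\end{equation}
We regard $P^\kappa$ as defined where $w_1,\tilde w_1\ne-1$ and $P\notin(-\infty,0]$. Along \eqref{linear},
\begin{equation}\label{Ploop}
P=\frac{1+|\alpha|^2}{(1+\alpha_1\zeta)(1-\bar\alpha_1/\zeta)}.
\end{equation}
For $\alpha_1\ne0$ and $\zeta=c\,\bar\alpha_1/|\alpha_1|$, the denominator is $1-|\alpha_1|^2+|\alpha_1|(c-1/c)$, which is real only for real $c$. Hence it is nonpositive only on the segment $[0,\bar\alpha_1]$ and on the antipodal segment. When $\kappa=1$, null lines with $|\alpha_1|=1$ occur, and for them these segments meet the unit circle. This is why we allow $b\ne0$.

Suppose that $|\alpha|\le1$ and that $b$ is a positive multiple of $\bar\alpha_1$. In the direction of $b$, the hemisphere $\Delta_b$ extends to the radius $(1+|b|)/(1-|b|)$. So it contains the first segment in its interior and misses the second. Applying \eqref{gauge} with $h=-\kappa\log(1+w_1)$, we see that \eqref{linear} is a regular disc for $P^\kappa$ with center $b$. This remains true for nearby $\alpha$ and $b$. Taking the residue at $\bar\alpha_1$, we get
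\begin{equation}\label{mean}
\frac1{2\pi i}\oint_{\partial\Delta_b}P\,\frac{d\zeta}{\zeta}=\frac{1+|\alpha|^2}{1+|\alpha_1|^2}.
\end{equation}

The case $\kappa=1$ is the flat model. The map $(u,\tilde u,\lambda)\mapsto[1:u:\lambda:\lambda\tilde u]$ identifies our two copies of $\C^{2m+1}$ with affine charts of $\C P^{2m+1}$. The contact structure and the involution are those induced by the Hermitian form $P$, of signature $(1,m)$. Thus $U=\HH^{m,1}\setminus0$, all real projective lines are admissible, and the line with $\alpha=0$ is timelike. In the gauge $P$ we have
\begin{equation}\label{rotation}
\lambda=\frac{\zeta-\bar\alpha_1}{1+\alpha_1\zeta},
\end{equation}
which is a rotation of the sphere.

\section{Compactness of the associated space of discs}

\subsection{Choosing the potential}\label{setting}
Let $D$ be a connected, relatively compact domain in a complex manifold of dimension $m$. Assume that its boundary $\Sigma$ is nonempty, real analytic and strictly pseudoconvex. Let $A$ and $B$ be holomorphic line bundles near $\overline D$, with $A$ positive. We fix real analytic Hermitian metrics on them, and write $e^{-\psi_A}$ and $e^{-\psi_B}$ for the lengths of local frames. We may assume that $\ddb\psi_A>0$.

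Take a real analytic defining function $\rho_0$ of $\Sigma$, positive on $D$, and put $\rho=1-e^{-C\rho_0}$. For large $C$ the form $-\ddb\rho$ is positive on a fixed collar of $\Sigma$, and it tends to zero uniformly on the rest of $D$. So we can fix $C$ such that
\begin{equation}\label{psh}
\ddb(\psi_A-\log\rho)>0\quad\text{on }D.
\end{equation}
We use the same letters for the holomorphic extensions $\rho(z,\tilde z)$, $\psi_A(z,\tilde z)$, $\psi_B(z,\tilde z)$ to a neighborhood of the diagonal $\tilde z=\bar z$.

For a positive integer $N$ we put $\delta=e^{-N^2}$, $L=(A^N\otimes B)^{-1}$, and
\begin{equation}\label{potential}
k=R(\rho)\,e^{-N\psi_A-\psi_B},\qquad R(t)=t\,\exp\Big(\frac1N\int_0^t\log\big(1+\tfrac{c}{\delta}\big)\frac{dc}{c}\Big).
\end{equation}
Changes of frame in $L$ act on $k$ by \eqref{gauge}. The function $R(t)/t$ is holomorphic and nowhere zero on $\C\setminus(-\infty,-\delta]$. In particular, $k(z,\bar z)$ is locally a real analytic defining function of $\Sigma$.

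The slowly varying factor mentioned in the introduction is
\[
\kappa(t)=\frac{tR'(t)}{R(t)}=1+\frac1N\log\Big(1+\frac t\delta\Big).
\]
For $t>0$ we have $\kappa(tc)-\kappa(t)=\frac1N\log\big(1+(c-1)\frac{t}{t+\delta}\big)$. Integrating, we obtain
\begin{equation}\label{slow}
\log\frac{R(tc)}{R(t)}=\kappa(t)\log c+O\Big(\frac{t}{N(t+\delta)}\Big).
\end{equation}
The estimate is uniform in $N$, in $t>0$, and in $c$ ranging over a compact subset of $\C\setminus(-\infty,0]$.

\subsection{Introducing rescaled coordinates}

\begin{lemma}\label{limits}
Consider sequences $N_j$ and $x_j\in D$, and put $t_j=\rho(x_j)$. Assume either that $N_j\to\infty$, or that $N_j$ is constant and $t_j\to0$. After passing to a subsequence, there are coordinates $w$ centered at $x_j$, and gauges, in which one of the following holds:
\begin{itemize}
\item[(I)] $t_j\to0$, $k\to P^\kappa$ for some $\kappa\in[1,\infty)$, and $\rho/t_j\to P$;
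\item[(II)] $k\to e^{-w\cdot\tilde w}$ and $\rho/t_j\to1$.
\end{itemize}
The convergence is uniform on compact subsets of the domain of the limit. Compact subsets of $\{w_1\ne-1\}$, respectively of $\C^m$, correspond to sets whose diameters tend to zero. If $N_j$ is constant, then (I) holds with $\kappa=1$. If $x_j$ is constant, then (II) holds.
\end{lemma}

\begin{proof}
Put $\kappa_j=\kappa(t_j)$. By a gauge transformation we divide $k$ by $R(t_j)$ and replace each of the weights $\psi=\psi_A,\psi_B$ by
\begin{equation}\label{diast}
\psi(z,\tilde z)-\psi(z,\bar x_j)-\psi(x_j,\tilde z)+\psi(x_j,\bar x_j)=O(|z-x_j|\,|\tilde z-\bar x_j|).
\end{equation}

Suppose first that $t_j\to0$. Give $v_1$ weight two and $v'=(v_2,\dots,v_m)$ weight one. By strict pseudoconvexity there are coordinates $v$ centered at $x_j$, ranging in a precompact family, in which
\[
\rho=t_j+\operatorname{Re}v_1-|v'|^2+(\text{terms of weight}\ge3).
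\]
Here $v_1/2$ is the sum of the linear and quadratic holomorphic terms of the Taylor series of $\rho$. Set $v_1=t_j(u_1-1)$ and $v'=\sqrt{t_j}\,u'$. Then $\rho/t_j\to P$ locally uniformly, and \eqref{diast} is $O(t_j)$. By \eqref{slow},
\begin{equation}\label{logk}
\log k=\kappa_j\log\frac{\rho}{t_j}+O\Big(\frac{t_j}{N_j(t_j+\delta_j)}\Big)+O(N_jt_j)
\end{equation}
on compact subsets of $\{P\notin(-\infty,0]\}$.

If $N_j$ is constant, both errors tend to zero and $\kappa_j\to1$. If $N_j\to\infty$ and $\kappa_j$ is bounded, then $t_j\le e^{-N_j^2+CN_j}$. So $t_j\to0$, and both errors again tend to zero. In these cases the Cayley transform gives (I).

It remains to treat the case $N_j,\kappa_j\to\infty$. We claim that, in a chart of fixed size, $-\kappa_j^{-1}\log k$ converges to the holomorphic extension of a strictly plurisubharmonic function. If $x_j$ converges in $D$, then $\kappa_j/N_j\to1$, and the claim follows from \eqref{slow} and \eqref{psh}. If $t_j\to0$, then $N_jt_j/\kappa_j\to0$, because for large $j$ either $t_j\le N_j^{-2}$ or $\kappa_j\ge N_j/2$. So \eqref{logk} gives the limit $-\log P$ near $u=(1,0)$.

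Now normalize $\log k$ itself as in \eqref{diast} and dilate the chart by $\sqrt{\kappa_j}$ about $x_j$. The Taylor terms of degree at least three tend to zero. After a linear change of coordinates, the quadratic terms converge to $-w\cdot\tilde w$. This gives (II).
\end{proof}

Arguing by contradiction, we deduce from Lemmas~\ref{limits} and~\ref{stable} that, for large $N$, the form $\omega=-\ddb\log k$ is K\"ahler on $D$ and the discs
\begin{equation}\label{constant}
f_x(\zeta)=\big(x,\ 2\zeta k_z(x,\bar x),\ \zeta k(x,\bar x)\big),\qquad \lambda=\zeta,\qquad x\in D,
\end{equation}
are all regular.

\subsection{The discs over the domain}
Choose a continuous $(1,0)$ vector field $\mathbf v$ on $D$ with $|\mathbf v|_\omega\le1$, equal to the unit $\omega$-gradient of $-\rho$ on a collar of $\Sigma$ that does not depend on $N$. For $y=(x,p)\in T^*D\otimes L$ we prescribe the center
\[
b(y)=\frac{c}{4\sqrt{1+|c|^2}},\qquad c=\frac{p\cdot\mathbf v}{k(x,\bar x)}.
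\]
A change of frame in $L$ multiplies $c$, and the parameter $\zeta$ normalized by $q'(0)>0$, by the same number of modulus one. So this prescription does not depend on the frame.

Let $\Omega\subset T^*D\otimes L$ be the set of all $y$ for which $f_x$ can be continued, by Lemma~\ref{stable}, to a family of regular discs $f_{ay}$, $0\le a\le1$, with centers $b(ay)$ and $f_{ay}(0)=ay$. Two such continuations agree on a set of parameters that is both open and closed, so they coincide. By Lemma~\ref{stable}, $\Omega$ is open and is locally a manifold of twistor lines. Multiplication of $(p,q,\lambda)$ by a number of modulus one, followed by a rotation of $\zeta$, preserves all our conditions. Hence $\Omega$ is invariant under the circle action on the fibers.

We define an invariant real analytic function on $\Omega$ by
\begin{equation}\label{r}
r=\frac1{2\pi i}\oint_{\partial\Delta_b}\rho(z,\tilde z)\,\frac{\theta}{q}=\sigma\cdot\frac1{2\pi i}\oint_{\partial\Delta_b}\rho(z,\tilde z)\,\frac{d\zeta}{\zeta}.
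\end{equation}
It is real by the antipodal symmetry, and it equals $\rho$ on the zero section.

\begin{lemma}\label{fibers}
For large $N$, the function $r$ has a zero on every ray in every fiber of $\Omega$. On the segment from the origin to the first zero, the last factor in \eqref{r} is positive. The radial derivative of $r$ is negative on this segment, except at the origin.
\end{lemma}

\begin{proof}
Otherwise the statement fails over points $x_j$ for a sequence $N_j\to\infty$. Apply Lemma~\ref{limits}. We may assume that $\mathbf v(x_j)$ converges in the coordinates $w$. In case (I) its limit is a positive multiple of $\partial/\partial w_1$, by \eqref{P}. Then, by \eqref{modelpq}, the limit of $b$ is a positive multiple of $\bar\alpha_1$. In case (II) every center is allowed.

By Section~\ref{models}, the discs \eqref{linear} with these limiting centers form a compact family of regular discs, as $\alpha$ ranges over a closed ball slightly larger than $\{\sigma\ge0\}$. Lemma~\ref{stable} deforms it to a family of regular discs for the $j$-th potential. By uniqueness, this family contains $f_{x_j}$. So the corresponding ball of covectors lies in $\Omega$ for large $j$.

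By \eqref{modelpq} and \eqref{mean}, the last factor in \eqref{r} is positive on this ball, and $r/t_j$ converges with all derivatives to
\[
\frac{1-(2\kappa-1)|\alpha|^2}{1+|\alpha_1|^2}\qquad\text{or}\qquad 1-2|\alpha|^2.
\]
Both functions are negative on the boundary of the ball. They have a negative definite Hessian at the origin and a negative radial derivative elsewhere. By circle invariance, the origin is also a critical point of $r$ on the fiber. Hence $r$ has the same three properties for large $j$, which is a contradiction.
\end{proof}

From now on $N$ is as large as Lemma~\ref{fibers} requires. Let $X_0\subset\Omega$ be the union of the segments in that lemma, and let $X\subset X_0$ be the subset where $r>0$. Then $X_0$ is a connected real analytic manifold with boundary, and the projection $\pi:X_0\to D$ is proper. The null lines in $X_0$ are exactly its boundary points.

The proof also applies with $N$ fixed, and gives the following fact.
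\begin{itemize}
\item[$(*)$] If $y_j\in X_0$ and $\rho(\pi(y_j))\to0$, then a subsequence of the rescaled discs $f_{y_j}$ converges to a disc \eqref{linear} for the potential $P$, with $|\alpha|\le1$.
\end{itemize}
Taking $y_j$ in the zero section, we find lines of $X$ that are admissible and timelike. Since $X$ is connected, all its lines have these properties.

\subsection{The discs over the boundary}
We compactify $X_0$ by adding one point over each point of $\Sigma$. Put $\overline X=X_0\cup\Sigma$ and extend $\pi$ by the identity on $\Sigma$. As neighborhoods of $x\in\Sigma$ we take the preimages of its neighborhoods in $\overline D$. Then $\overline X$ is a compact Hausdorff space.

\begin{lemma}\label{boundary}
The space $\overline X$ is a real analytic manifold with boundary, and $r$ extends to a defining function of its boundary. Near every point, $\overline X$ is identified with the set of timelike and null lines in a manifold of admissible twistor lines.
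\end{lemma}

\begin{proof}
Fix $x\in\Sigma$. The potential $k$ is holomorphic near $(x,\bar x)$, and it is nondegenerate there by strict pseudoconvexity. Formula \eqref{constant} still defines a disc $f_x$, now with $q\equiv0$. Let $\ell_x\subset Z(f_x)$ be the corresponding curve.

Rescale the coordinates $v$ at $x$ by $v_1=tu_1$, $v'=\sqrt t\,u'$, and let $t\to0$. Up to a constant factor, $k$ tends to $P$, and $\ell_x$ tends to a projective line of the flat model. Having normal bundle $\OO(1)^{2m}$ is an open condition. So $\ell_x$ is a twistor line, and it is null.

Let $Y$ be the manifold of nearby lines. It contains the lines $\ell_{x'}$ of \eqref{constant} for all $x'$ near $x$. Since $\rho/k$ is holomorphic and nonzero, the formula
\[
r=\frac1{2\pi i}\oint\frac{\rho}{k}\,\frac{\theta_+}{\lambda}
\]
defines a real analytic function on $Y$. The restriction of $\theta_+$ to a line is $\chi\,h(\zeta)\,d\zeta$ with $h$ nowhere zero. On $\ell_x$ we have $\lambda=\zeta$, and $\rho/k$ is constant. Hence $r/\chi$ is real analytic and nonzero near $\ell_x$. Since $d\chi\ne0$ along the null lines, $r$ is a defining function for them.

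We next map $\overline X$ to $Y$. Let $y_j\in X_0$ with $\pi(y_j)\to x$, and apply $(*)$. In fixed coordinates, the $z$-component of $f_{y_j}$ tends uniformly to $x$. The gauges \eqref{diast} change $\lambda$ by factors tending to one, so $\lambda$ tends to the rotation \eqref{rotation}. By \eqref{jpm} and the maximum principle, $f_{y_j}$ tends to $f_x$ composed with that rotation.

The limiting loops stay in a fixed annulus $C^{-1}<|\lambda|<C$, because the parameters $\alpha$ range over a compact set. The map $f_x$ is defined on all of $\C$, so we can realize $Z(f_x)$ with two patches overlapping along this whole annulus. Therefore, for a small neighborhood $V$ of $x$ in $\overline D$, every disc over $V$ represents a line of $Y$. We obtain a map
\[
\iota:\pi^{-1}(V)\to\{r\ge0\}\subset Y,
\]
with $\iota(x')=\ell_{x'}$ for $x'\in V\cap\Sigma$. The same convergence shows that $\iota$ is continuous at the points of $\Sigma$. Off $\Sigma$ it is a real analytic local diffeomorphism, by Lemma~\ref{stable}. It identifies the twistor germs, and it identifies the two functions called $r$. In particular, the lines of $Y$ are admissible, and those with $r>0$ are timelike.

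The map $\iota$ is injective. For $y\in X$, the section $q$ has two zeros on $\iota(y)$, and by \eqref{sigma} the residues of $\theta/q$ there are $\sigma>0$ and $-\sigma$. So $y=f_y(0)$ is recovered from the line as the zero with positive residue. If two boundary points of $X_0$ had the same image, then so would two nearby interior points, since $\iota$ is a local diffeomorphism. Finally, the lines $\ell_{x'}$ with $x'\in\Sigma$ are distinct from each other, and they are the only lines in the image on which $q\equiv0$.

It remains to show that the image is a neighborhood of $\ell_x$ in $\{r\ge0\}$. Let $V'\Subset V$ be a smaller open neighborhood of $x$, with frontier $\partial V'$ in $\overline D$. The compact set $\iota(\pi^{-1}(\partial V'))$ does not contain $\ell_x$. Choose a ball $\mathcal B\subset Y$ about $\ell_x$ that misses this set, with $\mathcal B\cap\{r>0\}$ connected. The compact set $\iota(\pi^{-1}(\overline{V'}))$ meets $\mathcal B\cap\{r>0\}$ in a nonempty subset that is both open and closed. So it contains $\mathcal B\cap\{r>0\}$, and hence also $\mathcal B\cap\{r\ge0\}$.

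Thus $\iota$ is a chart. Two such charts are analytically compatible, since they parametrize lines in the same twistor germs.
\end{proof}

By Lemmas~\ref{boundary} and~\ref{infinity}, $X$ carries an asymptotically hyperbolic quaternionic K\"ahler metric $g$. Its conformal infinity is a real analytic qc structure on the compact manifold $M=\partial\overline X$.

\subsection{A curvature lemma}
Recall that $(H,g_H)$ is \emph{qc-Einstein} if the torsion endomorphism of its Biquard connection vanishes \cite{IMV1}. This class contains the flat structure and all 3-Sasaki like structures.

\begin{lemma}\label{noteinstein}
For large $N$, no nonempty open subset of $M$ admits a compatible metric $g_H$ that is qc-Einstein.
\end{lemma}

\begin{proof}
The curvature of $g$ is the sum of the curvature tensor of quaternionic hyperbolic space and a tensor $\mathcal W$. The latter is a quartic form on the bundle $E$ associated with the standard representation of $Sp(m)$ \cite{Sal}. Let $\mathcal S\subset X$ be the set where $\mathcal W(e,e,\cdot,\cdot)=0$ for some $e\ne0$. By elimination theory, this is a closed algebraic condition on $\mathcal W$. So $\mathcal S$ is a real analytic subset of $X$.

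Suppose that a connected open subset of $M$ is qc-Einstein. By \cite{IMV1}, \cite{IMV2}, its normalized qc scalar curvature $S$ is constant, and it is locally the standard bundle over a quaternionic K\"ahler or hyperk\"ahler manifold. In particular, it is real analytic. Its analytic structure is that of $M$, because qc diffeomorphisms preserve the canonical coframing of \cite{MS1}. By \cite{AFISUV}, the metric
\[
u\,g_H+\big(u^2+\tfrac12Su\big)(\eta_1^2+\eta_2^2+\eta_3^2)+\frac{du^2}{4u^2+2Su},\qquad u\gg0,
\]
is quaternionic K\"ahler. It has the form \eqref{AH} with $r=1/u$. A real analytic filling is unique as a germ \cite{Biq1}, \cite[Theorem~1.1]{D}, so this metric is locally isometric to $g$.

In terms of arc length $t$, it reads $dt^2+a^2g_H+c^2\sum\eta_s^2$, where $a''=a$ and $c''=4c$. The Jacobi operator of $\partial_t$ is therefore $-1$ on $H$ and $-4$ on the span of the $I_s\partial_t$, exactly as in hyperbolic space. So $\mathcal W$ contributes nothing to it. This says that $\mathcal W(e,e,\cdot,\cdot)=0$ for $e$ in the quaternionic line of $E$ determined by $\partial_t$. Thus $\mathcal S$ has interior points, and $\mathcal S=X$.

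Now fix $x\in D$ and let $N\to\infty$. By Lemmas~\ref{limits} and~\ref{stable}, the metrics near $x$ subconverge smoothly to the metric defined by $e^{-w\cdot\tilde w}$. It suffices to show that the origin does not belong to $\mathcal S$ for this limit.

The zero section of the limit is the fixed point set of the circle, so it is totally geodesic. It is flat by translation invariance. Since hyperbolic space has negative curvature, $\mathcal W\ne0$. The group $U(m)$ fixes the line $\{w=p=0\}$ pointwise. So it lies in $Sp(m)$ and acts on $E$ as on a fiber of the normal bundle, $\C^m\oplus(\C^m)^*$. The only invariant quartics on this space are the multiples of $Q^2$, where $Q$ is the natural pairing. The Hessian of $Q^2$ at $e$ is $2\,dQ_e\otimes dQ_e+2Q(e)\operatorname{Hess}Q$. It is nonzero for $e\ne0$, because $Q$ is nondegenerate of rank $2m>1$.
\end{proof}

\subsection{Main theorem}

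\begin{thrm}\label{main}
Let $n\ge1$, and let $D$ be a connected, relatively compact domain in a complex manifold of dimension $n+1$, with nonempty, real analytic, strictly pseudoconvex boundary $\Sigma$. Let $A$ and $B$ be holomorphic line bundles near $\overline D$, with $A$ positive. Let $\overline X$ be the unit disc bundle of
\[
T^*\overline D\otimes(A^N\otimes B)^{-1},
\]
with its corners rounded. Then, for all sufficiently large $N$:
\begin{itemize}
\item[(i)] The interior of $\overline X$ carries a complete, asymptotically hyperbolic quaternionic K\"ahler metric. Its conformal infinity is a real analytic qc structure $H$ on the compact $(4n+3)$-dimensional manifold $M=\partial\overline X$.
\item[(ii)] A circle acts on $M$ by qc automorphisms, with fixed point set $\Sigma$. The distribution $H\cap T\Sigma$, together with one of the complex structures of $H$, is the given CR structure of $\Sigma$.
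\item[(iii)] No nonempty open subset of $M$ is conformal to a qc-Einstein structure. In particular, $M$ is nowhere locally equivalent to the standard sphere.
\end{itemize}
\end{thrm}

\begin{proof}
To prove (i), we have to identify the manifold $\overline X$ of Lemma~\ref{boundary} with the disc bundle. For small $\varepsilon>0$ we have $\overline X\cong\{r\ge\varepsilon\}$ and $\overline D\cong\{\rho\ge\varepsilon\}$, and $\varepsilon$ is a regular value of $\rho$. On the compact set $X_0\cap\{\rho\ge\varepsilon/2\}$ consider
\[
r_a=(1-a)\,r+a\,(\rho-C|p|^2),\qquad 0\le a\le1.
\]
Here $C$ is so large that $\rho-C|p|^2<0$ wherever $r=0$ on this set.

By Lemma~\ref{fibers}, each $r_a$ has a negative radial derivative off the zero section, and it equals $\rho$ on the zero section. So $\varepsilon$ is a regular value of every $r_a$, and its level sets stay in the interior of our compact set. Hence $\{r\ge\varepsilon\}$ is diffeomorphic to $\{C|p|^2\le\rho-\varepsilon\}$, which is the disc bundle with rounded corners.

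The circle action on $X_0$ extends to $\overline X$, since it acts on the germs $Z(f_x)$ for $x\in\Sigma$. Its fixed point set is the zero section $\overline D$, formed by the lines $\ell_x$. Let $I_1$ be the complex structure corresponding to the point $\zeta=0$ of $\ell_x$. The map $x\mapsto f_x(0)=(x,0,0)$ is holomorphic, so $I_1$ restricts to the complex structure of $\overline D$.

The circle fixes $T\overline D$ and rotates $I_2,I_3$. The invariant form $dr$ therefore vanishes on $I_2T\overline D$ and $I_3T\overline D$. Since $H$ is the maximal quaternionic subspace of $\ker dr$, we get $H\cap T\Sigma=T\Sigma\cap I_1T\Sigma$. This proves (ii). Part (iii) is Lemma~\ref{noteinstein}.
\end{proof}

\begin{cor}\label{corCR}
Every compact, connected, real analytic, strictly pseudoconvex CR manifold of dimension $2n+1\ge5$ is, with its CR structure, the fixed point set of a circle action on a compact qc manifold of dimension $4n+3$.
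\end{cor}

\begin{proof}
The CR manifold is a real analytic hypersurface in a complex manifold \cite{AH}. By Rossi's theorem \cite{Ro}, its pseudoconvex side can be completed to a normal Stein space with finitely many singular points. Resolve these by a sequence of blow-ups \cite{Hi}. The resolution has a relatively ample line bundle $A$. Adding a large multiple of a strictly plurisubharmonic function of the Stein space to its weight makes $A$ positive. Now Theorem~\ref{main} applies.
\end{proof}

\begin{cor}\label{corW}
Let $W$ be a compact connected manifold of dimension $4n+4\ge8$, built from handles of index at most $n+1$. Suppose that $TW$ is stably isomorphic, as a real bundle, to $V\oplus(V^*\otimes L)$ for complex vector bundles $V$ of rank $n+1$ and $L$ of rank one. Then the interior of $W$ carries a complete, asymptotically hyperbolic quaternionic K\"ahler metric, and $\partial W$ is a qc manifold.

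In particular, suppose that $W$ is built from handles of index at most two. For even $n$, it carries such a metric if and only if it is orientable. For odd $n$, it carries such a metric if and only if it is spin.
\end{cor}

\begin{proof}
Let $K$ be the complex determined by the handles of $W$. We first find a Stein domain $\overline D$ of complex dimension $m=n+1$ that is simple homotopy equivalent to $K$, by attaching one handle for each cell.

Assume that $m\ge3$. By general position, the attaching map of a cell of dimension $d\le m$ is homotopic to an embedding into the boundary of the part already constructed. Its normal bundle has rank $2m-d\ge d$. So the stable framing given by a trivialization of $V$ over the cell comes from an actual framing, which we use to attach the handle. The tangent bundle of the resulting handlebody is stably isomorphic to $V$. It is then isomorphic to $V$, since $2m>\dim K$. By Eliashberg's theorem \cite{El}, \cite{CE}, this almost complex structure is homotopic to the complex structure of a Stein domain.

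If $m=2$, we attach the $2$-handles along Legendrian representatives of the attaching loops. This again gives a Stein domain \cite{El}, \cite{CE}. Here $TD$ need not equal $V$. However, both $TD\oplus(T^*D\otimes L)$ and $V\oplus(V^*\otimes L)$ have $w_1=w_2=0$, so both are stably trivial over $K$.

Shrink $D$ to a sublevel set of a real analytic, strictly plurisubharmonic function. Give $L$ a holomorphic structure by the Oka principle. Apply Theorem~\ref{main} with $A$ trivial and $B=L^{-1}$.

Both $\overline X$ and $W$ are thickenings of $K$: they are simple homotopy equivalent to $K$, and the inclusions of their boundaries induce isomorphisms of fundamental groups. Their stable tangent bundles agree. By the theorem of Mazur and Wall \cite{Wall}, thickenings of dimension at least six and greater than $2\dim K$ are classified by their stable tangent bundles. So $\overline X$ and $W$ are diffeomorphic.

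For the last statement, stable real bundles over a $2$-complex are classified by $w_1$ and $w_2$. We have $w_2(V\oplus V^*\otimes L)\equiv(n+1)\,c_1(L)$, and every mod $2$ class of degree two on $K$ has an integral lift. This shows that the conditions are sufficient. They are necessary because quaternionic K\"ahler manifolds are orientable, and are spin in dimensions divisible by eight \cite{Sal}.
\end{proof}

\begin{cor}\label{corG}
Let $n\ge1$, and let $K\subset\R^{4n+4}$ be a finite connected simplicial complex of dimension at most $n+1$. The boundary $M$ of a smooth regular neighborhood of $K$ carries a real analytic qc structure, which is the conformal infinity of a complete quaternionic K\"ahler metric on the neighborhood. Consequently, every finitely presented group is the fundamental group of a compact qc manifold of dimension $4n+3$.
\end{cor}

\begin{proof}
The neighborhood is parallelizable and has handles of index at most $n+1$, so Corollary~\ref{corW} applies. The dual handles have index at least $3n+3$. Hence the projection $M\to K$ is $(3n+2)$-connected, and in particular $\pi_1(M)=\pi_1(K)$. Every finitely presented group is the fundamental group of a finite $2$-complex, and such a complex embeds in $\R^5$.
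\end{proof}

For example, $T^{n+1}\times S^{3n+2}$ is a qc manifold, and so is the product of $S^5$ with any closed orientable surface. The same holds for every connected sum of products $S^d\times S^{4n+3-d}$ with $1\le d\le n+1$.

\end{document}
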